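# Integral Seiberg–Witten characteristic classes and rational homological instability in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Seiberg–Witten characteristic classes with untwisted integer coefficients for the full orientation-preserving diffeomorphism group of a simply connected 4-manifold. In every positive even degree, and for suitable manifolds, they span an infinite-dimensional space of rational classes. It follows that homological stability for moduli spaces of smooth 4-manifolds fails with rational coefficients. This answers a question of Auckly and Ruberman.

## 1. Introduction

Manifolds are smooth and oriented. Write $S=S^2\times S^2$. For a closed 4-manifold $X$, let $X^\circ$ be the complement of an open disc, and identify $H^2(X)$ with $H_2(X)$. The group $\mathrm{Diff}_\partial$ consists of the diffeomorphisms that are the identity near the boundary. Extension by the identity gives the stabilization map
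$$s:\mathrm{Diff}_\partial(X^\circ)\to \mathrm{Diff}_\partial(X^\circ\# S).$$

### Previous results

Konno [Ko21, Theorem 1.1] constructed a class in $H^n(B\mathrm{Diff}(X,\mathfrak s);\mathbb Z/2)$ for each spin$^c$ structure $\mathfrak s$ of formal dimension $-n$, provided $b^+(X)\ge n+2$. The structure group must preserve $\mathfrak s$. For an integral class it must also preserve a homology orientation. The strongest later results in this direction that I know are the following; see also the survey [Ko26].

* Konno and Lin [KL] defined classes on all of $B\mathrm{Diff}^+(X)$, in the same range of degrees, with coefficients in $\mathbb Z/2$ or in a local system. For simply connected $X$ and $k>0$, they proved that $s_*$ on $H_k(B\mathrm{Diff}_\partial(X^\circ\# gS);\mathbb Z)$ is not an isomorphism for infinitely many $g$. Their unstable homology classes are 2-torsion.
* Konno [Ko24] found $(\mathbb Z/2)^\infty$ in $H_k(B\mathrm{Diff}(E(n)\#kS);\mathbb Z)$. Baraglia [Ba] independently proved infinite generation in degree one, and found $\mathbb Z^\infty$ for an index two subgroup.
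* Auckly and Ruberman [AR] found $\mathbb Z^\infty$ in the homology of the classifying space of the *Torelli* group. They write that "it would be of interest to show that homology stability for BDiff fails with rational coefficients."

### New results

Let $X$ be closed and simply connected. For a characteristic class $c\in H_2(X)$, put $d(c)=(c^2-2\chi(X)-3\sigma(X))/4$. Let $\mathcal S(X)$ be the set of such $c$ with $d(c)=-1$. Let $I^k(X)$ be the group of all functions $\varphi:\mathcal S(X)^k\to\mathbb Z$ invariant under the diagonal action of $\mathrm{Diff}^+(X)$. Tensor product of functions makes $\bigoplus_k I^k(X)$ a graded ring.

**Theorem A.** *Suppose $b^+(X)\ge3$. The Seiberg–Witten equations define a homomorphism of graded rings*
$$\bigoplus_{k\ \mathrm{even}} I^k(X)\to H^*(B\mathrm{Diff}^+(X);\mathbb Z),\qquad \varphi\mapsto \mathbb{SW}_\varphi .$$
*These classes are pulled back from the mapping class group, and have the following properties.*

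*(a) For each homology class $\alpha$ of degree $k$, the number $\langle \mathbb{SW}_\varphi,\alpha\rangle$ depends only on the values of $\varphi$ on finitely many orbits.*

*(b) If $X=X'\#S$ and $k>0$, then $\mathbb{SW}_\varphi$ pulls back to zero on $B\mathrm{Diff}_\partial(X'^\circ)$.*

No spin$^c$ structure or homology orientation needs to be preserved, and the degree is not bounded in terms of $b^+$. The main result is that these classes are rationally non-trivial.

**Theorem B.** *Let $k$ be even, and assume one of the following.*

1. *$k\ge4$ and $X=X_0\#gS$, where $X_0$ is any closed simply connected 4-manifold, $g$ is sufficiently large in terms of $X_0$ and $k$, and $b^+(X)$ is even.*
2. *$2\le k\le 2m$ and $X=\#_m(K3\#S)$.*

*Then there are $\varphi_1,\varphi_2,\ldots\in I^k(X)$ and classes $\alpha_1,\alpha_2,\ldots\in H_k(B\mathrm{Diff}_\partial(X^\circ);\mathbb Z)$, represented by flat bundles over the torus $T^k$, such that:*

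*(i) $\langle\mathbb{SW}_{\varphi_i},\alpha_i\rangle\neq0$, and $\langle\mathbb{SW}_{\varphi_j},\alpha_i\rangle=0$ for $j>i$;*

*(ii) $2s_*\alpha_i=0$, and $2\alpha_i$ maps to zero in $H_k(B\mathrm{Homeo}_\partial(X^\circ);\mathbb Z)$.*

**Corollary C.** *Let $X$ and $k$ be as in Theorem B.*

1. *$H_k(B\mathrm{Diff}^+(X);\mathbb Q)$ and $H_k(\pi_0\mathrm{Diff}^+(X);\mathbb Q)$ are infinite-dimensional. So is the cokernel of $H^k(B\mathrm{Homeo}^+(X);\mathbb Q)\to H^k(B\mathrm{Diff}^+(X);\mathbb Q)$.*
2. *The stabilization map out of $H_k(B\mathrm{Diff}_\partial(X^\circ);\mathbb Q)$ has infinite-dimensional kernel. The stabilization map into it has infinite-dimensional cokernel.*

*In particular, for every closed simply connected $X_0$, every even $k\ge4$ and **every** sufficiently large $g$, the map*
$$s_*:H_k(B\mathrm{Diff}_\partial(X_0^\circ\#gS);\mathbb Q)\to H_k(B\mathrm{Diff}_\partial(X_0^\circ\#(g+1)S);\mathbb Q)$$
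*is not an isomorphism.*

For example, $H_2(\pi_0\mathrm{Diff}(K3\#S);\mathbb Q)$ is infinite-dimensional. For simply connected manifolds of even dimension at least six, by contrast, stability holds [GRW] and the homology of $B\mathrm{Diff}$ is finitely generated in each degree [BKK].

I make no claim about odd degrees or about the Yang–Mills classes of [Ko21]. The non-vanishing examples all have $b^+\ge k+2$.

### Method and credits

The one-parameter Seiberg–Witten invariants of all spin$^c$ structures form a twisted 1-cocycle. This idea is due to Ruberman [Ru01], Konno–Lin [KL] and Baraglia [Ba]. We take its even cup powers, in which the orientation twist cancels.

We evaluate these powers on commuting diffeomorphisms obtained by pushing a surgery circle, a construction of Wall [Wa1]. Qiu [Qi] has studied the Seiberg–Witten theory of such surgeries analytically. Here no new analysis is needed. Our diffeomorphisms commute with one whose invariant is known from Ruberman's work, and the cocycle identity then determines their invariants.

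Separating orbits by divisibility follows [Ba, Ko24]. The dissolving argument in §6 follows [HKW].

## 2. The classes

### The cocycle

Let $Z$ be closed and simply connected with $b^+(Z)\ge3$, and fix a homology orientation. Let $w(f)=\pm1$ record the action of $f\in\mathrm{Diff}^+(Z)$ on it. Let $A(Z)$ be the free abelian group on $\mathcal S(Z)$, with action $f\cdot[c]=w(f)[f_*c]$.

We use the following standard facts [Ru98; Ru01, §2]. Call a pair $p=(\text{metric},\text{perturbation})$ *regular* if its moduli space is empty for every $c\in\mathcal S(Z)$. Generic pairs are regular. For regular $p,p'$, the signed count $SW_c(p,p')$ of solutions over a generic path from $p$ to $p'$ is independent of the path. It is additive under concatenation, vanishes for all but finitely many $c$, and satisfies
$$SW_{f_*c}(f_*p,f_*p')=w(f)\,SW_c(p,p').$$

Fix a regular $p$ and put
$$\theta_Z(f)=\sum_c SW_c(p,f_*p)\,[c]\in A(Z).$$
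Then $\theta_Z(fg)=\theta_Z(f)+f\cdot\theta_Z(g)$. If $f_t$ is an isotopy starting at the identity, every $(f_t)_*p$ is regular, so $\theta_Z(f_1)=0$. Thus $\theta_Z$ is a cocycle on $\pi_0\mathrm{Diff}^+(Z)$. Changing $p$ changes it by a coboundary. If $g$ and $h$ commute, then
$$(h-1)\,\theta_Z(g)=(g-1)\,\theta_Z(h).\tag{1}$$

Now let $X$ be as in Theorem A. We blow up once, which will let us treat spin and non-spin manifolds together. Put $Z=X\#\overline{\mathbb{CP}}{}^2$, with exceptional class $E$. The map $[c]\mapsto[c+E]$ identifies $A(X)$ with a direct summand of $A(Z)$ as a $\mathrm{Diff}_\partial(X^\circ)$-module. Projecting $\theta_Z$ to this summand gives a cocycle
$$\theta:\pi_0\mathrm{Diff}_\partial(X^\circ)\to A(X).$$

The map $\pi_0\mathrm{Diff}_\partial(X^\circ)\to\pi_0\mathrm{Diff}^+(X)$ is onto. Its kernel is a quotient of the fundamental group of the oriented frame bundle, so has order at most two. The kernel acts trivially on the torsion-free group $A(X)$, so $\theta$ vanishes on it. We obtain
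$$[\theta]\in H^1(\pi_0\mathrm{Diff}^+(X);A(X)).$$

For even $k$ we have $w^k=1$, so each $\varphi\in I^k(X)$ is an equivariant homomorphism $A(X)^{\otimes k}\to\mathbb Z$. Define
$$\mathbb{SW}_\varphi=\varphi_*\big([\theta]^{\cup k}\big),$$
and pull it back to $B\mathrm{Diff}^+(X)$. It is independent of $p$ and, since $k$ is even, of the homology orientation.

### Ruberman's calculation

Let $F\in H_2(S)$ be the class of a factor. For a closed simply connected $M$ and $\mu\in2H_2(M)$, define an isometry of $H_2(M\#S)$ by
$$e_\mu(x)=x+(x\cdot\mu)F-(x\cdot F)\mu-\tfrac12\mu^2(x\cdot F)F.$$
We have $e_\mu e_{\mu'}=e_{\mu+\mu'}$. Each $e_\mu$ lies in the identity component of the real orthogonal group, so preserves homology orientations.

An isometry is determined by its restriction to $F^\perp$. Indeed, one that fixes $F^\perp$ pointwise sends the other factor $F^*$ to $F^*+nF$, and comparing squares gives $n=0$.

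Put $N=S\#\overline{\mathbb{CP}}{}^2\cong\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$. In the standard basis $H,E_1,E_2$, we may choose the identification so that $F=H+E_2$ and $E=H+E_1+E_2$. Ruberman's diffeomorphism $\rho\in\mathrm{Diff}_\partial(N^\circ)$ is the composition of the reflections in $(-1)$-spheres of classes $H\pm E_1+E_2$. These classes are $E$ and $2F-E$. On $F^\perp$, the composition acts by $x\mapsto x-4(x\cdot E)F$. Hence $\rho_*=e_{-4E}$.

**Theorem 2.1** (Ruberman [Ru01, §4]). *Let $M$ be closed and simply connected with $b^+(M)\ge2$, and let $c\in H_2(M)$ be characteristic with $d(c)=0$. The sum of the coefficients of $\theta_{M\#N}(\mathrm{id}\#\rho)$ over the $\rho$-orbit of $c+E$ equals $\varepsilon\, SW_M(c)$. Here $\varepsilon=\pm1$ is fixed by orientation conventions and does not depend on $c$.*

Up to the choice between push-forward and pull-back, this sum is Ruberman's invariant $SW_{tot}$.

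**Remark 2.2.** The same formula holds for any $\rho'\in \mathrm{Diff}_\partial(N^\circ)$ with $\rho'_*=\rho_*$. To see this, write $\rho'=\rho u$, where $u$ acts trivially on homology. The coefficient of $\theta_{M\#N}(\mathrm{id}\#u)$ at $c+E+2mF$ is, up to sign, the families invariant of the mapping torus. Since $(E+2mF)^2=\sigma(N)$, the gluing formula of Baraglia and Konno [BK] applies. It expresses this invariant as $SW_M(c)$ times the Euler number of the bundle $H^+(N)$ over the circle. That bundle is trivial, so the coefficient is zero. The cocycle identity now gives the claim.

### Proof of Theorem A

Multiplicativity follows from the definition. For (a), note that $[\theta]^k\cap\alpha$ lies in the coinvariants of $A(X)^{\otimes k}$. These form the free abelian group on the orbits in $\mathcal S(X)^k$.

For (b), we have $Z=X'\#N$, and $\rho$ commutes with $G'=\mathrm{Diff}_\partial(X'^\circ)$. A class fixed by $e_{-4nE}$ with $n\ne0$ is orthogonal to both $F$ and $E$, so is not characteristic. Thus $\langle\rho\rangle$ acts freely on the characteristic classes of $N$.

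Choose one representative of each orbit. Let $A_0\subset A(Z)$ be spanned by the classes whose $N$-component is a chosen representative. Then $\rho-1$ is injective on $A(Z)$, and
$$A(Z)=A_0\oplus(\rho-1)A(Z)$$
as $G'$-modules. Write $\theta_Z(\rho)=a+(\rho-1)b$ with $a\in A_0$. For $g\in G'$, identity (1) gives
$$(\rho-1)\theta_Z(g)=(g-1)a+(\rho-1)(g-1)b.$$
Hence $\theta_Z(g)=(g-1)b$. So $[\theta]$ restricts to zero on $G'$, and so do its positive powers. ∎

## 3. Tori in the moduli space

### Pushing an arc

Let $W$ be a compact connected 4-manifold with boundary. Let $a:I\times D^3\to W$ be a tubular neighbourhood of a neatly embedded arc, and let $V$ be the closure of its complement. Let $\mathcal E$ be the space of embeddings of $I\times D^3$ that agree with $a$ near $\partial I\times D^3$. There are homomorphisms
$$\pi_1\mathcal E\to\pi_1\mathrm{Emb}_\partial(I,W)\to\pi_2W.$$
The first is injective with image of index at most two, because the space of normal framings is $\Omega SO(3)$. The second is onto by general position. It is an isomorphism when $W$ is simply connected, by Dax's theorem: its kernel is a quotient of $\mathbb Z[\pi_1W\setminus\{1\}]$ (see [Ga]).

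So for $\lambda\in\pi_2W$ there is a loop in $\mathcal E$ that sweeps out $2\lambda$. Extend it to an ambient isotopy of $W$ relative to the boundary. The time-one map gives an element of $\mathrm{Diff}_\partial(V)$, which we call a *push along $2\lambda$*.

If $W$ is simply connected, this defines a homomorphism $P:2H_2(W)\to\pi_0\mathrm{Diff}_\partial(V)$. It is compatible with enlarging $W$. It also satisfies
$$hP(\mu)h^{-1}=P(h_*\mu)\tag{2}$$
for every $h\in\mathrm{Diff}_\partial(W)$ that is the identity near the image of $a$.

Now let $\gamma$ be a circle in a closed simply connected $M$, with tubular neighbourhood $\nu$. For a suitable framing,
$$(M\setminus\operatorname{int}\nu)\cup (D^2\times S^2)=M\#S,\qquad F=[\mathrm{pt}\times S^2].$$
If $W\subset M$ meets $\nu$ in the image of $a$, a push extends by the identity to $M\#S$.

**Lemma 3.1.** *With a suitable orientation convention, a push $f$ along $\mu$ acts on $H_2(M\#S)$ by $e_\mu$.*

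*Proof.* Represent $x\in F^\perp$ by a surface $\Sigma\subset M\setminus\nu$, and let $\psi_t$ be the ambient isotopy of $M$. The 3-chain $\{\psi_t\Sigma\}$ has boundary $f\Sigma-\Sigma$. Its intersections with $\gamma$ correspond to those of $\Sigma$ with the torus $\{\psi_t^{-1}\gamma\}$, which has class $\pm\mu$. Deleting a 3-ball around each intersection gives $f_*x-x=\pm(x\cdot\mu)F$. The sign is universal, and we choose conventions that make it positive. Thus $f_*=e_\mu$ on $F^\perp$, and hence everywhere. ∎

### Commuting pushes

A *hyperbolic system* in $M$ is a collection of classes $R_1,\lambda_1,\dots,R_k,\lambda_k\in H_2(M)$ with
$$R_i\cdot R_j=\lambda_i\cdot\lambda_j=0,\qquad R_i\cdot\lambda_j=\delta_{ij}.$$

**Lemma 3.2.** *Given a hyperbolic system, there are disjoint regular neighbourhoods $W_1,\dots,W_k\subset M$ of connected 2-complexes such that $\lambda_j$ comes from $\pi_2W_j$. Moreover, $W_1$ can be taken simply connected with $H_2(W_1)=\langle R_1,\lambda_1\rangle$. In particular, $\partial W_1$ is a homology sphere.*

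*Proof.* We first construct $W_k,\dots,W_2$ as neighbourhoods of immersed spheres, keeping the complement simply connected. Suppose $W_k,\dots,W_{j+1}$ have been constructed, with complement $C$. The classes $\lambda_j$ and $R_j$ are orthogonal to $\lambda_{j+1},\dots,\lambda_k$, so they come from $H_2(C)=\pi_2C$. Represent $\lambda_j$ by an immersed sphere in $C$. It has the algebraic dual $R_j$. By Casson's lemma [Ca, Lecture I], finger moves make its complement in $C$ simply connected. Let $W_j$ be a regular neighbourhood of the resulting sphere.

Now let $C$ be the complement of $W_2\cup\dots\cup W_k$, and take a handle decomposition of $C$ with one 0-handle. For each 1-handle, introduce a cancelling pair of a 2-handle and a 3-handle. Since $\pi_1C=1$, we can slide the new 2-handles over the old ones until their attaching circles represent the free generators given by the 1-handles. The 0-handle, the 1-handles and these new 2-handles then form a contractible manifold $C_0$.

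The other 2-handles generate $H_2(C)$. Introduce two more cancelling pairs, and slide their 2-handles until they represent $R_1$ and $\lambda_1$. Let $W_1$ be the union of $C_0$ and these two 2-handles. ∎

Choose a ball $W_0$ disjoint from $W_1,\dots,W_k$. Choose $\gamma$ to meet each of $W_0,\dots,W_k$ in one boundary-parallel arc. Put $X=M\#S$, and form $X^\circ$ by deleting a disc in $W_0\setminus\nu$.

For $1\le j\le k$, let $f_j$ be a push along $2\lambda_j$ in $W_j$. These diffeomorphisms have disjoint supports. They define a homomorphism $\mathbb Z^k\to\mathrm{Diff}_\partial(X^\circ)$. Let
$$\alpha\in H_k(B\mathrm{Diff}_\partial(X^\circ);\mathbb Z)$$
be the image of the fundamental class of $T^k=B\mathbb Z^k$.

**Proposition 3.3.** *We have $2s_*\alpha=0$, and $2\alpha$ maps to zero in $H_k(B\mathrm{Homeo}_\partial(X^\circ);\mathbb Z)$.*

*Proof.* Let $V_1$ be the closure of $W_1\setminus\nu$. The class $\alpha$ is the image of $[f_1]\times[T^{k-1}]$ under
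$$B\mathrm{Diff}_\partial(V_1)\times B\mathbb Z^{k-1}\to B\mathrm{Diff}_\partial(X^\circ).$$
In each case it therefore suffices to kill $2[f_1]$ in the abelianized mapping class group of a region disjoint from the supports of $f_2,\dots,f_k$.

*Stabilization.* Join the new summand $S$ to $W_1$ by a tube that misses $\nu$ and $W_2,\dots,W_k$. This enlarges $W_1$ to $W^+\cong W_1\#S$, and $V_1$ to $V^+$.

View the new summand as the result of surgery on a second small circle, in the interior of $V_1$. Push that circle along $2\lambda_1$ inside $V_1$. This gives $h\in\mathrm{Diff}_\partial(W^+)$ that is the identity near $\nu$. By Lemma 3.1 and $\lambda_1^2=0$, we have $h_*F^*=F^*-2\lambda_1$, where $F^*$ is the dual factor of the new summand. By (2),
$$f_1^2=P(4\lambda_1)=P(2F^*)\,h\,P(2F^*)^{-1}h^{-1}\quad\text{in }\pi_0\mathrm{Diff}_\partial(V^+).$$

*Homeomorphisms.* We use two facts about a compact simply connected 4-manifold with connected boundary, both contained in Orson and Powell's calculation of topological mapping class groups [OP].

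* If the boundary is a homology sphere, every isometry of $H_2$ is induced by a homeomorphism fixing the boundary.
* If the boundary has $b_1\le1$, a homeomorphism fixing the boundary and acting trivially on $H_2$ is isotopic to the identity relative to the boundary.

The first fact gives a homeomorphism $h$ of $W_1$ acting by $-1$ on $H_2(W_1)$. We may take it to be the identity on a collar containing $W_1\cap\nu$. On $H_2(V_1)=H_2(W_1)\oplus\mathbb ZF$, the maps $f_1$ and $hf_1h^{-1}$ act by $x\mapsto x\pm2(x\cdot\lambda_1)F$, with opposite signs. Since $\partial V_1=\partial W_1\#(S^1\times S^2)$, the second fact shows that $hf_1h^{-1}f_1$ is trivial in $\pi_0\mathrm{Homeo}_\partial(V_1)$. ∎

## 4. The evaluation formula

Keep the notation of §3, and assume that $b^+(M)\ge2$ and that $k\geq 2$ is even. A *basic class* of $M$ will mean a characteristic class $c$ with $d(c)=0$ and $SW_M(c)\ne0$.

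**Proposition 4.1.** *For $\varphi\in I^k(X)$, up to an overall sign,*
$$\langle\mathbb{SW}_\varphi,\alpha\rangle=\sum_{c_1,\dots,c_k}\Big(\prod_{i}SW_M(c_i)\Big)\operatorname{sgn}(\det \ell)\sum_{m\in\mathbb Z^k/\ell\mathbb Z^k}\varphi(c_1+2m_1F,\dots,c_k+2m_kF).\tag{3}$$
*Here $\ell$ is the matrix $(c_i\cdot\lambda_j)$, and the outer sum is over tuples of basic classes with $\det\ell\ne0$.*

*Proof.* Let $G=\mathbb Z^k$ act through $f_1,\dots,f_k$. By Lemma 3.1, $f_j$ acts on homology by $e_{2\lambda_j}$.

*Step 1: decomposing the module.* If $x\cdot F\neq0$, then $e_\mu$ changes the $H_2(M)$-component of $x$ by $-(x\cdot F)\mu$. So the classes in $\mathcal S(X)$ with $x\cdot F\ne0$ span a free $\mathbb ZG$-module. Its first cohomology vanishes, since $k\ge2$.

The remaining elements of $\mathcal S(X)$ are the classes $c+2mF$, where $c$ is characteristic in $M$, $d(c)=0$ and $m\in\mathbb Z$. For fixed $c$ they span a summand $A_c\cong\mathbb Z[t^{\pm1}]$, with $t^m=[c+2mF]$. An element $g\in G$ acts on $A_c$ as $t^{\ell_c(g)}$, where $\ell_c:G\to\mathbb Z$ sends the $j$th generator to $c\cdot\lambda_j$. Thus
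$$H^1(G;A(X))=\bigoplus_cH^1(G;A_c).$$

*Step 2: the class of $\theta$.* In $Z=X\#\overline{\mathbb{CP}}{}^2$, the ball $W_0$ has been blown up. Let $f_0$ be a push along $-2E$ in the blown-up ball. It commutes with $G$, because the supports are disjoint. By Lemma 3.1, it preserves the summand $A_c\subset A(Z)$ spanned by the classes $c+E+2mF$, and acts there as $t$.

Let $\theta_c$ be the component of $\theta_Z$ in this summand, and put $P_c(t)=\theta_c(f_0)$. The set $\nu\cup W_0$ is a regular neighbourhood of a null-homotopic circle, so it lies in a ball in $M$. We use this ball to write $Z=M\#N$. Then $f_0$ is supported in $N^\circ$, and $(f_0^2)_*=\rho_*$.

The $\rho$-orbit of $c+E$ corresponds to the even powers of $t$. The coefficients of these powers in $\theta_c(f_0^2)=(1+t)P_c(t)$ sum to $P_c(1)$. By Theorem 2.1 and Remark 2.2,
$$P_c(t)=\varepsilon\,SW_M(c)+(t-1)Q_c(t)$$
for some Laurent polynomial $Q_c$.

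For $g\in G$, identity (1) gives $(t-1)\theta_c(g)=(t^{\ell_c(g)}-1)P_c(t)$. Therefore
$$\theta_c(g)=\varepsilon\,SW_M(c)\,\frac{t^{\ell_c(g)}-1}{t-1}+(g-1)Q_c .$$
The cocycle $n\mapsto(t^n-1)/(t-1)$ represents a generator $u$ of $H^1(\mathbb Z;\mathbb Z[t^{\pm1}])\cong\mathbb Z$. We have shown that
$$[\theta_c|_G]=\varepsilon\,SW_M(c)\,\ell_c^*u.$$

*Step 3: the cup product.* The component of $[\theta]^k$ with coefficients in $A_{c_1}\otimes\dots\otimes A_{c_k}=\mathbb Z[\mathbb Z^k]$ is
$$\Big(\prod_iSW_M(c_i)\Big)\,\ell^*U.$$
Here $\ell=(\ell_{c_1},\dots,\ell_{c_k}):G\to\mathbb Z^k$, and $U=u\times\dots\times u$ generates $H^k(\mathbb Z^k;\mathbb Z[\mathbb Z^k])$.

If $\det\ell=0$, then $\ell$ factors through a free abelian group of rank less than $k$, and $\ell^*U=0$.

Otherwise $\ell$ induces a finite covering of tori. In that case $\ell^*U\cap[T^k]$ is $\operatorname{sgn}(\det\ell)$ times the transfer of $U\cap[T^k]=\pm1$. The transfer of $1$ to $H_0(G;\mathbb Z[\mathbb Z^k])=\mathbb Z[\mathbb Z^k/\ell\mathbb Z^k]$ is the sum of all the cosets. Applying $\varphi$ gives (3). ∎

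## 5. Making the sum non-zero

Symmetries of $SW_M$ can make the terms of (3) cancel. We prevent this by knot surgery on tori whose homology classes are linearly dependent.

A *K3-piece* is a copy of the complement of an open tubular neighbourhood of a regular fibre in $E(2)=K3$.

**Theorem 5.1.** *Let $k=2r\geq 2$. Let $M_0$ be a closed simply connected 4-manifold with $b^+\ge2$ that contains $r$ disjoint K3-pieces and has a basic class. If $k=2$, assume that $0$ is a basic class. Then the conclusion of Theorem B holds for $X=M_0\#S$.*

The proof occupies the rest of this section.

### The tori

Write $E(2)$ as the fibre sum of two copies of $E(1)$, with neck $T^2\times S^1\times[0,4]$. Take the deleted fibre on the side attached at $4$. Let $a,b\subset T^2$ be the standard curves, which are vanishing cycles on both sides. The three rim tori
$$a\times S^1\times\{1\},\qquad b\times S^1\times\{2\},\qquad (a+b)\times S^1\times\{3\}$$
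are disjoint and have square zero. The class of the third is the sum of the classes of the first two.

Take parallel copies $b',a'$ of $b,a$. Capping the annuli $b'\times\mathrm{pt}\times[0,4]$ and $a'\times\mathrm{pt}\times[0,4]$ with vanishing discs gives two $(-2)$-spheres. They are geometrically dual to the first two tori. Each also meets the third torus once.

Doing this in each K3-piece gives $3r$ disjoint tori $T_u\subset M_0$, indexed by pairs $u=(l,v)$ with $1\le l\le r$ and $1\le v\le3$. Their classes have the form
$$T_{l,1}=R_{2l-1},\qquad T_{l,2}=R_{2l},\qquad T_{l,3}=R_{2l-1}+R_{2l}.$$
We also obtain $(-2)$-spheres $\Sigma_1,\dots,\Sigma_k$ with $\Sigma_i\cdot R_j=\delta_{ij}$. Put
$$\lambda_j=\Sigma_j+R_j-\sum_{i<j}(\Sigma_i\cdot \Sigma_j)R_i.$$
Then $(R_j,\lambda_j)$ is a hyperbolic system. Let $\mathcal H$ be its span, so that $H_2(M_0)=\mathcal H\oplus\mathcal H^\perp$.

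The lattice $\mathcal H$ is spanned by the classes $R_j$ and $\Sigma_j+R_j$, all represented by tori of square zero. By the adjunction inequality, every basic class of $M_0$ lies in $\mathcal H^\perp$.

### Knot surgery

Knot surgery replaces a neighbourhood of a square-zero torus $T\subset Y$ by $S^1\times(S^3\setminus\nu K)$, matching the longitude of $K$ with the meridian of $T$. Suppose that $Y$ and $Y\setminus T$ are simply connected and $b^+(Y)\ge2$. We use two results about the resulting manifold $Y_K$.

* Under the natural isometry $H_2(Y_K)\cong H_2(Y)$, the element $\sum_c SW(c)[c]$ of the group ring is multiplied by $\Delta_K([2T])$, where $\Delta_K$ is the symmetrized Alexander polynomial ([FS98]; [FS09, Lecture 3]).
* $Y_K\#S\cong Y\#S$ [Bay, Theorem 1].

We perform surgery on all the $T_u$, with knots $K_u$. In each case we match the meridian of $K_u$ with the $S^1$-factor of the neck. Call the result $M$.

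To apply the two results successively, we check the fundamental groups. The neck circle is null-homotopic in the complement of all the tori, because it bounds a disc in a section on the side attached at $0$. Each inserted knot group is normally generated by its meridian, so it dies. Its longitude, which is the meridian of the corresponding torus, dies too.

By van Kampen's theorem, after any set of these surgeries, the fundamental group of the complement of a remaining torus $T_u$ is a quotient of $\pi_1(M_0\setminus T_u)$. This group is trivial because $T_u$ has a dual sphere. The same argument shows that each surgered manifold is simply connected. Hence both results apply at every stage. In particular $M\#S\cong X$.

Let $x=(x_{u,i})\in\mathbb Z^{3rk}$, where $1\le i\le k$. Put $x_{u,0}=0$ and $x_{u,-i}=-x_{u,i}$. By Seifert's realization theorem, there are knots with
$$\Delta_{K_u}(t)=(1-2k)+\sum_{i=1}^k\big(t^{x_{u,i}}+t^{-x_{u,i}}\big).$$
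Write $M(x)$ for the resulting manifold.

A *selection* is a function $\tau$ from the set of indices $u$ to $\{-k,\dots,k\}$. Put
$$\omega_\tau(x)=\sum_ux_{u,\tau(u)}T_u,\qquad \delta_\tau=(1-2k)^{\#\tau^{-1}(0)}.$$
Then
$$\sum_cSW_{M(x)}(c)[c]=\sum_{b,\tau}SW_{M_0}(b)\,\delta_\tau\,[b+2\omega_\tau(x)],\tag{4}$$
where $b$ runs over the basic classes of $M_0$. Write $\omega_i$ for $\omega_\tau$ when $\tau$ is constant with value $i$.

### A linear relation that isolates terms of one sign

Choose integers $n_1,\dots,n_k$ with the following properties.

* **(N1)** The $|n_i|$ are distinct and non-zero.
* **(N2)** If $\sum\epsilon_in_i=0$ with $\epsilon_i\in\{0,\pm1\}$, then $\epsilon_1=\dots=\epsilon_k$.
* **(N3)** If $\sum n_ib_i=0$ with the $b_i$ basic classes of $M_0$, then $b_1=\dots=b_k$.
* **(N4)** There is a basic class $b_0$ of $M_0$ with $(\sum n_i)b_0=0$.

If $k\ge4$, work in the hyperplane $\sum n_i=0$. There (N4) is automatic, and (N1)–(N3) exclude only finitely many proper subspaces. If $k=2$, work in all of $\mathbb Z^2$ and take $b_0=0$.

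For a tuple $\boldsymbol\tau=(\tau_1,\dots,\tau_k)$ of selections, define linear maps
$$L_{\boldsymbol\tau}(x)=\sum_in_i\,\omega_{\tau_i}(x),\qquad L(x)=\sum_in_i\,\omega_i(x).$$
Call $\boldsymbol\tau$ *special* if $L_{\boldsymbol\tau}$ vanishes on $\ker L$.

**Lemma 5.2.** *If $\boldsymbol\tau$ is special, then one of the following holds:*

* *$\det(\omega_{\tau_i}(x)\cdot\lambda_j)=0$ for all $x$;*
* *there are signs $\kappa_1,\dots,\kappa_r$ with $\tau_i(l,v)=\kappa_l\,i$ for all $i,l,v$.*

*Proof.* Put $p_u=\sum_in_ix_{u,i}$ and $p'_u=\sum_in_ix_{u,\tau_i(u)}$. These are linear forms in $x_{u,1},\dots,x_{u,k}$. The kernel of $L$ is cut out by the forms $p_{l,1}+p_{l,3}$ and $p_{l,2}+p_{l,3}$.

Since $\boldsymbol\tau$ is special, $p'_{l,1}+p'_{l,3}$ and $p'_{l,2}+p'_{l,3}$ are rational combinations of those forms. Different indices $u$ involve disjoint sets of variables. Hence for each $l$ there is a single $\kappa_l\in\mathbb Q$ with
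$$p'_{l,v}=\kappa_l\,p_{l,v}\qquad(v=1,2,3).$$

Suppose some $\kappa_l=0$, and let $u=(l,v)$. The coefficient of $x_{u,j}$ in $p'_u$ is $\sum\epsilon_in_i$, where $\epsilon_i=\pm1$ if $\tau_i(u)=\pm j$ and $\epsilon_i=0$ otherwise. By (N2), $\tau_i(u)$ is independent of $i$. So columns $2l-1$ and $2l$ of the matrix are both constant, and the determinant vanishes.

Suppose instead that every $\kappa_l\ne0$. Then all $k$ variables occur in $p'_u$. So $\pi(i)=|\tau_i(u)|$ is a permutation, and $\operatorname{sgn}(\tau_i(u))\,n_i=\kappa_ln_{\pi(i)}$. Comparing the largest absolute values gives $|\kappa_l|=1$. By (N1), $\pi$ is the identity, and so $\tau_i(u)=\kappa_l\,i$. ∎

### Proof of Theorem 5.1

For a prime $q$, define
$$\varphi^{q}(y_1,\dots,y_k)=\begin{cases}1&\text{if }\sum n_iy_i\text{ is a non-zero element of }qH_2(X),\\0&\text{otherwise.}\end{cases}$$
This function is invariant under every isometry of $H_2(X)$. So it lies in $I^k(X)$, and it is unaffected by the choice of a diffeomorphism $M(x)\#S\cong X$.

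Choose an integer vector $x^0\in\ker L$ with $L_{\boldsymbol\tau}(x^0)\ne0$ for all of the finitely many non-special $\boldsymbol\tau$. Let $q$ be an odd prime that divides none of these vectors, and none of the non-zero vectors $\sum n_ib_i$ with the $b_i$ basic for $M_0$. All large primes qualify.

The polynomial $D(x)=\det(\omega_i(x)\cdot\lambda_j)$ is not identically zero. So we can choose $x\equiv x^0\pmod q$ with $D(x)\ne0$. Apply §3 to $M(x)$ and the system $(R_j,\lambda_j)$. Transport the resulting class by a diffeomorphism $(M(x)\#S)^\circ\cong X^\circ$, and call it $\alpha^q$.

We claim that $\langle\mathbb{SW}_{\varphi^q},\alpha^q\rangle\ne0$. Substitute (4) into (3), and consider a non-zero term. It involves a tuple
$$y_i=b_i+2\omega_{\tau_i}(x)+2m_iF.$$
The three summands lie in $\mathcal H^\perp$, $\mathcal H$ and $H_2(S)$ respectively. So $q$ divides both $\sum n_ib_i$ and $L_{\boldsymbol\tau}(x)$.

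By the choice of $q$ and (N3), all the $b_i$ equal one class $b$, and $\boldsymbol\tau$ is special. The determinant in (3) is non-zero, so the second case of Lemma 5.2 holds. Then every $\delta_{\tau_i}=1$. Each $\kappa_l$ multiplies two columns, so the determinant equals $2^kD(x)$.

The term is therefore $SW_{M_0}(b)^k\operatorname{sgn}D(x)$. Since $k$ is even, all non-zero terms have the same sign.

There is at least one such term. Take $b_i=b_0$, $\tau_i\equiv i$ and $m=0$. Then $\sum n_iy_i=2L(x)$. This is divisible by $q$, and it is non-zero because $D(x)\ne0$. The claim follows.

Each orbit in $\mathcal S(X)^k$ lies in the support of $\varphi^q$ for only finitely many $q$. By Theorem A(a), a fixed homology class therefore pairs to zero with $\mathbb{SW}_{\varphi^q}$ for all large $q$. Choose primes $q_1<q_2<\cdots$ growing fast enough, and put $\varphi_i=\varphi^{q_i}$ and $\alpha_i=\alpha^{q_i}$. This gives (i). Proposition 3.3 gives (ii). ∎

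## 6. Geography

**Proposition 6.1.** *Let $X_0$ be closed and simply connected, and let $r\ge1$. For every sufficiently large $g$ with $b^+(X_0)+g$ even, there is a closed simply connected symplectic 4-manifold $M_0$ that contains $r$ disjoint K3-pieces and satisfies $M_0\#S\cong X_0\#gS$.*

*Proof.* Call a closed simply connected spin symplectic 4-manifold *good* if it comes with a symplectic torus of square zero whose complement is simply connected. The K3 surface with a regular fibre is good. We use the following results.

* **(G1)** A fibre sum of spin symplectic manifolds along symplectic tori of square zero is symplectic, and is spin for a suitable gluing. Disjoint, homologically independent Lagrangian tori become symplectic after a small perturbation of the form [Go95, §1].
* **(G2)** If $P$ is a spin fibre sum of good manifolds $Y_1$ and $Y_2$, then $P\#S\cong Y_1\#Y_2\#2S$ ([Go91, Lemma 4]; see also [HKW, Proposition 2]).
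* **(G3)** There is a good manifold of positive signature [Pa].
* **(G4)** Closed simply connected 4-manifolds with the same signature and parity become diffeomorphic after adding suitable numbers of copies of $S$ [Wa2].

A spin fibre sum of good manifolds is good: use a parallel torus in the neck and van Kampen's theorem. Both $\chi$ and $\sigma$ are additive under these sums. By (G2) and induction, an iterated sum $P$ of good manifolds $Y_1,\dots,Y_n$ satisfies
$$P\#S\cong Y_1\#\cdots\#Y_n\#nS.\tag{5}$$

We first construct a good manifold $Q$ with $\chi=100$ and $\sigma=-64$. Start with the product of two surfaces of genus two, with standard curves $a_1,b_1,a_2,b_2$ on each factor. The Lagrangian tori
$$a_1\times a_1,\qquad b_1\times a_2,\qquad a_2\times b_1,\qquad b_2\times b_2$$
are disjoint and homologically independent. Their fundamental groups normally generate that of the product. Using (G1), sum a K3 surface along each of them.

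In one of these K3 surfaces, first perturb the form so that a Lagrangian rim torus from §5 is symplectic too. The complement of this torus and the fibre is simply connected, since each has a dual sphere missing the other. So $Q$, with this rim torus, is good.

By (G3), after summing several copies, there is a good $Y$ with $\sigma(Y)=16e$ and $e\ge4$. Define two good manifolds:

* $U_1$ is the sum of $Y$ and $e$ copies of K3;
* $U_2$ is the sum of $Y$, $Q$ and $e-4$ copies of K3.

Both have signature zero, and $\chi(U_2)-\chi(U_1)=100-96=4$. Since $\chi+\sigma\equiv0\pmod4$ for symplectic 4-manifolds, $\chi(U_1)=4n$ and $\chi(U_2)=4(n+1)$ for some $n>0$.

Put $j=0$ if $X_0$ is spin. Otherwise choose $j>0$ with $16\mid\sigma(X_0)+j$. In the spin case this divisibility holds by Rokhlin's theorem. Summing copies of $Y$ with at least $r$ copies of K3 gives a good manifold $B$ of signature $\sigma(X_0)+j$ that contains $r$ disjoint K3-pieces. Then $B'=B\#j\overline{\mathbb{CP}}{}^2$ has the same signature and parity as $X_0$.

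Let $M_0$ be the sum of $B$, $z_1$ copies of $U_1$ and $z_2$ copies of $U_2$, blown up $j$ times away from the K3-pieces. By (5),
$$M_0\#S\cong B'\#z_1U_1\#z_2U_2\#(z_1+z_2+1)S.$$

By (G4), there is an $h$ such that each $U_i\#hS$ is a connected sum of at least $h$ copies of $S$, and $B'\#hS\cong X_0\#h'S$ for some $h'$. If $z_1+z_2\ge h$, we can absorb the summands $U_i$ one at a time and then replace $B'$. This gives $M_0\#S\cong X_0\#gS$, where
$$\chi(X_0)+2g=\chi(B')+2+4\big(nz_1+(n+1)z_2\big).$$

Every large integer has the form $nz_1+(n+1)z_2$ with $z_1,z_2\ge0$ and $z_1+z_2\geq h$. So every large $g$ of one parity occurs. Since $b^+(M_0)$ is odd, this is the parity for which $b^+(X_0)+g$ is even. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* In case 1, take $M_0$ from Proposition 6.1 with $r=k/2$. It is symplectic with $b^+\ge2$, so its canonical class is basic by Taubes's theorem [Ta]. Theorem 5.1 applies.

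In case 2, take $M_0=E(2m)$. It contains $m$ disjoint K3-pieces, and $M_0\#S\cong\#_m(K3\#S)$ by (5). Its Seiberg–Witten polynomial is $(t-t^{-1})^{2m-2}$, where $t$ corresponds to the fibre class [FS09]. The constant term is non-zero, so $0$ is basic. Theorem 5.1 applies again. ∎

*Proof of Corollary C.* By Theorem B(i), every non-trivial rational combination of the $\alpha_i$ pairs non-trivially with some $\mathbb{SW}_{\varphi_j}$. Likewise, every non-trivial combination of the $\mathbb{SW}_{\varphi_j}$ pairs non-trivially with some $\alpha_i$.

The classes $\mathbb{SW}_\varphi$ come from $\pi_0\mathrm{Diff}^+(X)$. So the $\alpha_i$ remain independent in the rational homology of that group and of $B\mathrm{Diff}^+(X)$. By Theorem B(ii), classes pulled back from $B\mathrm{Homeo}^+(X)$ vanish on all the $\alpha_i$. So the $\mathbb{SW}_{\varphi_j}$ are independent modulo such classes. This proves part 1.

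By Theorem B(ii), the $\alpha_i$ lie in the kernel of rational stabilization. By Theorem A(b), they are independent modulo the image of the preceding stabilization. This proves part 2.

The final assertion follows because one of $b^+(X_0)+g$ and $b^+(X_0)+g+1$ is even. ∎
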